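\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{ntn}{Notation}[section]
\newtheorem{dfn}[ntn]{Definition}
\theoremstyle{plain}
\newtheorem{lem}[ntn]{Lemma}
\newtheorem{prp}[ntn]{Proposition}
\newtheorem{thm}[ntn]{Theorem}
\newtheorem{cor}[ntn]{Corollary}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\del}{\partial}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title[Symplectic local systems on the space of plane curves]{Extensions of symplectic local systems and normal functions on the space of smooth plane curves}
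\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be the space of smooth plane curves of degree $d\ge 5$. We compute the first cohomology of $U$ with coefficients in every irreducible symplectic local system. It vanishes except for the third fundamental representation, where it is spanned by the class of the Ceresa cycle. This is the counterpart for plane curves of the theorem of Johnson and Hain on the moduli space of all curves. As applications we classify the normal functions on $U$ with values in these local systems, and we find the generators of the relative completion of $\pi_1(U)$.
\end{abstract}

\keywords{Plane curve, discriminant, monodromy, normal function, Ceresa cycle, Johnson homomorphism, Radon transform}
\subjclass{14D05, 14D07, 14H50, 20J06, 32S40}
\maketitle
\tableofcontents

\section{Introduction}

In the 1980s Johnson computed the abelianization of the Torelli group of a closed surface of genus $g\ge3$. Rationally it is $\bigwedge^3V/V$, where $V$ is the first homology of the surface \cite{J80,J85}. Hain \cite{H95} turned this into a statement about the moduli space $\mathcal M_g$. Each partition $\lambda$ with at most $g$ rows gives an irreducible representation $V_\lambda$ of $\Sp(V)$, and so a local system $\VV_\lambda$. The group $H^1(\mathcal M_g,\VV_\lambda)$ is one-dimensional for $\lambda=[1^3]$ and zero otherwise. It follows that the normal function of the Ceresa cycle $C-C^-$ of \cite{C83} is essentially the only one with values in these local systems. This computation is also the first step in Hain's presentation of the relative completion of the mapping class group $\Mod_g$ \cite{H97}.

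We consider the same problem for plane curves. Let $U$ be the complement of the discriminant in the projective space of complex plane curves of degree $d$. Put $\Gamma=\pi_1(U)$ and $g=\binom{d-1}{2}$. For $d=3$ the groups $H^1(U,\VV_\lambda)$ are given by modular forms, and infinitely many of them are nonzero. For $d=4$ the space $U$ dominates $\mathcal M_3$, and the answer can be read off from Hain's theorem. For $d\ge5$ plane curves are special in moduli.

The study of $\Gamma$ goes back to Dolgachev and Libgober \cite{DL81}, and L\"onne \cite{L09} found a presentation. Beauville \cite{B86} showed that the image of $\Gamma$ in $\Sp_{2g}(\ZZ)$ has finite index, and Carlson and Toledo \cite{CT99} showed that the kernel is large. Salter \cite{S19} proved that the image in $\Mod_g$ also has finite index. These results describe quotients of $\Gamma$, so they bound its first cohomology only from below. Arguments with fiber powers of the universal curve, in the manner of Nori \cite{N93}, give upper bounds, but they need $d$ to be large compared with $|\lambda|$. To our knowledge it was not known for any $d\ge5$ whether only finitely many $\lambda$ contribute. We determine all of the groups.

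\begin{thm}\label{thm-main}
Let $d\ge5$. For every partition $\lambda$ with at most $g$ rows,
\[
H^1(U,\VV_\lambda)\simeq
\begin{cases}\QQ&\text{if }\lambda=[1^3];\\ 0&\text{else.}\end{cases}
\]
The nonzero group is spanned by the pullback of the Johnson class. If $\lambda$ has at least three rows, the same holds on every connected finite \'etale cover of $U$.
\end{thm}

We make no claim about covers when $\lambda$ has at most two rows. The proof does not use Johnson's computation of the abelianization. We view a cocycle as an affine action of $\Gamma$, and we study the Lie algebra generated by the logarithms of the Picard--Lefschetz transformations. These logarithms turn out to satisfy the relations $[e,[e,e']]=2e$. Up to sign, these are the relations of the electrical Lie algebras of Lam and Pylyavskyy \cite{LP15}, who showed that they define the symplectic Lie algebra for a chain of even length. In our setting a single triple bracket measures the difference from the symplectic Lie algebra. We show that this bracket is a multiple of a wedge product of three vanishing cycles.

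The rest of this section fixes notation for symplectic representations. Section~\ref{sec-group} draws from L\"onne's presentation the facts about commuting elements of $\Gamma$ that we need. Section~\ref{sec-lie} bounds the cohomology for all but three partitions. Section~\ref{sec-final} treats those three with the help of the Radon transform, completes the proof, and gives the applications.

\subsection{Transvections}

\begin{ntn}
Coefficients are rational throughout, and $d\ge5$, so that $g\ge6$. We write $V$ for the first homology of the curve over the base point of $U$, and $\langle-,-\rangle$ for its intersection form. For $a,b\in V$ define elements of $\fsp(V)$ by
\[
N_a(w)=\langle a,w\rangle a,\qquad
N_{a,b}(w)=\langle a,w\rangle b+\langle b,w\rangle a .
\]
Then, for $X\in\fsp(V)$,
\begin{equation}\label{eq-brackets}
[N_a,N_b]=\langle a,b\rangle N_{a,b},\qquad
[X,N_{a,b}]=N_{Xa,b}+N_{a,Xb}.
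\end{equation}
For a subspace $W\subseteq V$ let $\fs(W)$ be the span of the $N_w$ with $w\in W$. This is a Lie subalgebra of dimension $\binom{\dim W+1}{2}$, and $\fs(V)=\fsp(V)$. A set of vectors is \emph{connected} if one gets a connected graph by joining $u$ and $u'$ whenever $\langle u,u'\rangle\neq0$.
\end{ntn}

\begin{lem}\label{lem-generate}
If $\Sigma$ is a connected set that spans $W$, then the $N_u$ with $u\in\Sigma$ generate $\fs(W)$.
\end{lem}
\begin{proof}
Let $u_0,\dots,u_k$ be a shortest path in $\Sigma$ between its endpoints, with $k\ge1$. By \eqref{eq-brackets}, $[N_{u_k},N_{u_0,u_{k-1}}]$ is a nonzero multiple of $N_{u_0,u_k}$. By induction on $k$, the generated algebra contains $N_{u,u'}$ for all $u,u'\in\Sigma$.
\end{proof}

\subsection{Symplectic representations}

Let $\omega\in V\otimes V$ be the invariant tensor. Let $T_r$ be the quotient of $V^{\otimes r}$ by the span of all tensors that have $\omega$ in some pair of positions. If $|\lambda|=r$, then $V_\lambda\subseteq T_r$ is the image of an idempotent Young symmetrizer \cite[\S17.3]{FH91}. The image of the same idempotent on $W^{\otimes r}$ is the Schur functor $S_\lambda W$.

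\begin{lem}\label{lem-tensor}
Let $W\subseteq V$ be a subspace.
\begin{enumerate}
\item If $\dim W\le g$, then $W^{\otimes r}\to T_r$ is injective, and $V_\lambda\cap W^{\otimes r}=S_\lambda W$.
\item Suppose that $W$ lies in a symplectic subspace $W'$ with $\dim W'\le g$. Then every $x\in T_r$ that is killed by $\fs(W^\perp)$ lies in $W^{\otimes r}$.
\end{enumerate}
\end{lem}
\begin{proof}
We first note that if $\dim W\le g$, then some Lagrangian $\Lambda$ meets $W$ trivially. Write $W=W_1\oplus R$ with $W_1$ symplectic and $R$ the radical. Choose an orthogonal decomposition $V=W_1\oplus W_2\oplus V'$ with $\dim W_2=\dim W_1$ and $R\subseteq V'$. Take for $\Lambda$ the sum of the graph of an anti-isometry $W_1\to W_2$ and a Lagrangian of $V'$ that meets $R$ trivially.

The projection $V\to V/\Lambda$ kills $\omega$. So it induces a map $T_r\to(V/\Lambda)^{\otimes r}$, and this map is injective on $W^{\otimes r}$. This proves (1).

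In (2), $x$ lifts to a tensor that is invariant under $\Sp(W'^\perp)$. By the first fundamental theorem of invariant theory, the lift is built from vectors of $W'$ and copies of $\omega_{W'^\perp}=\omega-\omega_{W'}$. Hence $x\in W'^{\otimes r}$.

Let $\phi\ne0$ be a linear form on $W'$ that vanishes on $W$. Choose $u\notin W'$ with $\langle u,-\rangle=\phi$ on $W'$, and $q\in W'$ with $\phi(q)=1$. Then $u\in W^\perp$, so $N_ux=0$. Since $\langle u-q,q\rangle=1$, the space $W'\cap(u-q)^\perp$ has dimension at most $g-1$. Apply the first paragraph to its image in $(u-q)^\perp/\QQ(u-q)$. This gives a Lagrangian $\Lambda$ of $V$ that contains $u-q$ and meets $W'$ trivially.

Let $E$ be the derivation of $W'^{\otimes r}$ induced by the projector $w\mapsto\phi(w)q$. Modulo $\Lambda$, the tensors $N_ux$ and $Ex$ agree. So $Ex=0$, which means that $x\in(\ker\phi)^{\otimes r}$. As $\phi$ was arbitrary, $x\in W^{\otimes r}$.
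\end{proof}

\begin{ntn}
A basis of $W$ gives a multigrading on $W^{\otimes r}$. For basis vectors $u,w$ we write $u\del_w$ for the derivation that sends $w$ to $u$ and the other basis vectors to zero. If $u\neq w$ and $u$ does not occur in $x$, then $(u\del_w)^jx=0$ exactly when $x$ has degree less than $j$ in $w$.

For $\lambda=[k+m,k]$ we write elements of $S_\lambda W$ as sums of products of $m$ vectors and $k$ bivectors, subject to the Pl\"ucker relations. If $W$ has basis $a,b$, then $S_\lambda W$ consists of the elements $f(a,b)(a\wedge b)^k$, where $f$ is a binary form of degree $m$.
\end{ntn}

\section{Meridians and their centralizers}\label{sec-group}

\subsection{Generators and relations}

Consider the directed graph with vertex set $\{1,\dots,d-1\}^2$ and arrows
\[
(i,j)\to(i+1,j),\qquad (i,j)\to(i,j+1),\qquad (i+1,j+1)\to(i,j).
\]
It triangulates a square, and each triangle is an oriented cycle. We use the following part of L\"onne's presentation. The convention for composing loops only affects the direction in which the vertices are numbered.

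\begin{thm}[\cite{L09}]\label{thm-lonne}
The group $\Gamma$ is generated by meridians $t_p$ of the discriminant, one for each vertex $p$. They satisfy, among other relations,
\begin{align*}
t_pt_q&=t_qt_p&&\text{if $p$ and $q$ are not adjacent;}\\
t_pt_qt_p&=t_qt_pt_q&&\text{if $p$ and $q$ are adjacent;}\\
t_pt_qt_st_p&=t_qt_st_pt_q&&\text{for each triangle $p\to q\to s\to p$ with $s=p+(1,1)$.}
\end{align*}
\end{thm}

The discriminant is irreducible, so its meridians form a single conjugacy class. Let $\rho\colon\Gamma\to\Sp(V)$ be the monodromy. By the Picard--Lefschetz formula, and after fixing the sign of the intersection form, a meridian $t$ acts by $\rho(t)=1+N_\delta$. We call the vanishing cycle $\delta\neq0$ the \emph{vector} of $t$. It is defined up to sign. The vectors $\delta_p$ of the $t_p$ span $V$, because $\Gamma$ has no invariants in $V$.

For an arrow $p\to q$ put
\[
t_{pq}=t_{qp}:=t_pt_qt_p^{-1}=t_q^{-1}t_pt_q .
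\]
Given the braid relations, the third relation says that $t_p$ commutes with $t_{qs}$. Conjugating this by $t_q^{-1}$ and by $t_s$ gives the same statement for the other two vertices. Thus
\begin{equation}\label{eq-triangle}
t_s\text{ commutes with }t_{pq}\text{ whenever }\{p,q,s\}\text{ is a triangle.}
\end{equation}

\begin{dfn}
A \emph{braid pair} is an ordered pair of meridians that is conjugate in $\Gamma$ to $(t_p,t_q)$ for some adjacent vertices $p,q$.
\end{dfn}

\begin{lem}\label{lem-pairs}
All braid pairs are conjugate. The signs of the $\delta_p$ can be chosen so that $\langle\delta_p,\delta_q\rangle=1$ for every arrow $p\to q$. The vectors of non-adjacent vertices are orthogonal.
\end{lem}
\begin{proof}
Conjugation by $tt't$ exchanges the members of a braid pair $(t,t')$. If $(t,t')$ and $(t',t'')$ are braid pairs and $t$ commutes with $t''$, then conjugation by $tt't''$ takes the first pair to the second. If $\{p,q,s\}$ is a triangle, then $(t_p,t_q)$ is conjugate to $(t_{pq},t_q)$, and hence by \eqref{eq-triangle} to $(t_q,t_s)$. So any two edges with a common vertex give conjugate pairs, and the first claim follows.

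Commuting transvections have orthogonal vectors. Transvections that satisfy the braid relation are equal, or their vectors have pairing $\pm1$. If they were equal for one edge, they would be equal for all edges, and the $\delta_p$ would not span $V$.

For a triangle $p\to q\to s\to p$, relation \eqref{eq-triangle} gives $\langle\delta_q+\langle\delta_p,\delta_q\rangle\delta_p,\delta_s\rangle=0$. So the product of the pairings along the three arrows is $1$. The signs on the arrows therefore form a cocycle on the triangulated square, and hence a coboundary.
\end{proof}

This recovers the intersection form found by Pham \cite{P65}. We fix such signs. The vector of $t_{pq}$ is then $\delta_p+\delta_q$. For an array $(x_{i,j})$, extended by zero outside the graph,
\begin{equation}\label{eq-pairing}
\Big\langle\sum_p x_p\delta_p,\delta_{i,j}\Big\rangle
=x_{i-1,j}+x_{i,j-1}+x_{i+1,j+1}-x_{i+1,j}-x_{i,j+1}-x_{i-1,j-1}.
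\end{equation}

\begin{lem}\label{lem-basis}
The $\delta_{i,j}$ with $j\le d-2$ form a basis of $V$. There are linear relations $\sum x_p\delta_p=0$ with arbitrarily prescribed coefficients $x_{1,1},x_{2,1},x_{1,2}$.
\end{lem}
\begin{proof}
Put $y_{i,j}=x_{i,j}-x_{i-1,j}-x_{i,j-1}+x_{i-1,j-1}$. The right side of \eqref{eq-pairing} equals $y_{i+1,j+1}-y_{i,j}$.

Suppose that $x$ is supported on the vertices with $j\le d-2$, and that \eqref{eq-pairing} vanishes at those vertices. Then $y$ is a $d\times(d-1)$ Toeplitz matrix whose row sums and column sums are zero. Among its $2d-2$ diagonal values, any $d$ consecutive ones sum to zero, and so do any $d-1$ consecutive ones. Hence $y=0$ and $x=0$. So these $2g$ vectors have an invertible Gram matrix.

For any function $h$ on $\ZZ/d$, the array $x_{i,j}=h(i-j)-h(i)-h(-j)+h(0)$ vanishes when $i$ or $j$ is $0$ or $d$. It makes \eqref{eq-pairing} vanish at every vertex, so it is a relation. Take $h$ supported on $\{0,2,-2\}$. Since $d\ge5$, the three coefficients are $2h(0)$, $h(0)-h(2)$ and $h(0)-h(-2)$.
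\end{proof}

\subsection{The corner square}

\begin{ntn}\label{ntn-corner}
Let $\Gamma_0$ be the subgroup generated by the $t_{i,j}$ with $i,j\le2$. Let $W_0$ be the four-dimensional span of their vectors. Put
\begin{gather*}
s_0=t_{1,1},\quad s_1=t_{2,1},\quad s_2=t_{1,2},\quad s_3=t_{1,1}^{-1}t_{2,2}t_{1,1},\\
s_1'=t_{3,1},\quad s_2'=t_{1,3},\quad s_3'=t_{3,3}.
\end{gather*}
The following holds by Theorem~\ref{thm-lonne} and \eqref{eq-triangle}.
\begin{itemize}
\item The meridians $s_1,s_2,s_3$ commute with one another.
\item For $i=1,2,3$, both $(s_i,s_0)$ and $(s_i',s_i)$ are braid pairs.
\item The meridian $s_i'$ commutes with $s_j$ for $j\in\{0,1,2,3\}\smallsetminus\{i\}$.
\end{itemize}
Let $b,a_i,k_i$ be the vectors of $s_0,s_i,s_i'$, with signs chosen so that
\[
\langle a_i,b\rangle=\langle k_i,a_i\rangle=1 .
\]
Then $a_1,a_2,a_3,b$ is a basis of $W_0$. The radical of $W_0$ is spanned by the differences $a_i-a_j$. Hence $W_0$ lies in a symplectic subspace of dimension $6\le g$. Also $k_i\notin W_0$, since $k_i$ is not orthogonal to this radical.
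\end{ntn}

\begin{prp}\label{prp-centralizer}
There are meridians that commute with $\Gamma_0$ and whose vectors form a connected set spanning $W_0^\perp$. There are also meridians that commute with $s_0$ and whose vectors form a connected set spanning $b^\perp$.
\end{prp}
\begin{proof}
The $t_{i,j}$ with $\max(i,j)\ge4$ commute with $\Gamma_0$. Their vectors form a connected set that contains $\delta_{4,4}$.

Write $p=(3,1)$, $q=(3,2)$ and $s=(3,3)$. The meridian
\[
t=t_s^{-1}t_{pq}t_s=t_pt_{qs}t_p^{-1}
\]
has vector $u=\delta_{3,1}+\delta_{3,2}+\delta_{3,3}$. It commutes with $t_{1,1}$ and $t_{1,2}$, since $t_p,t_q,t_s$ do. By \eqref{eq-triangle}, the first expression shows that $t$ commutes with $t_{2,1}$, and the second that it commutes with $t_{2,2}$. By symmetry, a meridian with vector $u'=\delta_{1,3}+\delta_{2,3}+\delta_{3,3}$ also commutes with $\Gamma_0$. Both $u$ and $u'$ pair nontrivially with $\delta_{4,4}$.

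Now let $\sum x_p\delta_p\in W_0^\perp$. By Lemma~\ref{lem-basis} we may assume that $x_{1,1}=x_{2,1}=x_{1,2}=0$. Applying \eqref{eq-pairing} at the four vertices of the corner square gives
\[
x_{2,2}=0,\quad x_{3,2}=x_{3,1},\quad x_{2,3}=x_{1,3},\quad x_{3,3}=x_{3,2}+x_{2,3}.
\]
So the vector is a combination of $u$, $u'$ and the $\delta_{i,j}$ with $\max(i,j)\ge4$.

For the second claim take all $t_{i,j}$ with $\max(i,j)\ge3$. Their vectors are connected. Their span lies in $b^\perp$ and contains $W_0^\perp$ and $k_1,k_2,k_3$, so it equals $b^\perp$.
\end{proof}

\section{The Lie algebra of a cocycle}\label{sec-lie}

\subsection{Logarithms of meridians}

\begin{ntn}
In this section $M=V_\lambda$ with $r=|\lambda|\ge1$. We fix a subgroup $\Gamma'\subseteq\Gamma$ of finite index and a cocycle $c\colon\Gamma'\to M$. The cocycle defines a homomorphism $\hat\rho=(c,\rho)\colon\Gamma'\to M\rtimes\Sp(V)$.

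For a meridian $t$ with vector $\delta$, choose $l>0$ with $t^l\in\Gamma'$. The element $\hat\rho(t^l)$ is unipotent, and we put
\[
e_t=\tfrac1l\log\hat\rho(t^l)=N_\delta+m_t\in\fsp(V)\ltimes M .
\]
This does not depend on $l$, and $m_t\in M$ is linear in $c$. Commuting meridians have commuting logarithms. For $\gamma\in\Gamma'$ we have $e_{\gamma t\gamma^{-1}}=\operatorname{Ad}(\hat\rho(\gamma))e_t$.

For $i=0,\dots,3$ write $e_i=e_{s_i}$ and $\ad_i=\ad e_i$. Define
\[
\tau(c)=\ad_1\ad_2\ad_3(e_0).
\]
By \eqref{eq-brackets} this element maps to zero in $\fsp(V)$. So it lies in $M$, and it is linear in $c$.
\end{ntn}

\begin{lem}\label{lem-local}
Let $H\subseteq\Gamma$ be a subgroup. Suppose that $x\in M$ lies in the Lie algebra generated by the $e_t$, where $t$ runs over the meridians in $H$.
\begin{enumerate}
\item If $H=\Gamma_0$, then $x\in S_\lambda W_0$.
\item If $H$ is generated by a braid pair with vectors $v,w$, then $x\in S_\lambda\Span(v,w)$.
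\end{enumerate}
\end{lem}
\begin{proof}
If a meridian $t$ with vector $u$ commutes with $H$, then $N_ux=[e_t,x]=0$. So (1) follows from Proposition~\ref{prp-centralizer} and Lemmas~\ref{lem-generate} and~\ref{lem-tensor}.

For (2), we may conjugate the whole generating set and assume that the pair is $(s_1,s_0)$. Then $x\in W_0^{\otimes r}$, and $x$ is killed by $N_{k_2}$ and $N_{k_3}$. On $W_0^{\otimes r}$ the operator $N_{k_i}$ acts as $k_i\del_{a_i}$. By Lemma~\ref{lem-tensor}(1), applied to $W_0+\QQ k_i$, neither $a_2$ nor $a_3$ occurs in $x$.
\end{proof}

\subsection{Braid pairs}

\begin{dfn}
The cocycle $c$ is \emph{split on braid pairs} if, for every braid pair $(t,t')$,
\begin{equation}\label{eq-electric}
[e_t,[e_t,e_{t'}]]=2e_t
\end{equation}
and the logarithms of $tt't^{-1}$ and $t^{-1}t't$ lie in the Lie algebra generated by $e_t$ and $e_{t'}$.
\end{dfn}

\begin{prp}\label{prp-split}
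The cocycle $c$ is split on braid pairs in each of these cases:
\begin{enumerate}
\item $\lambda$ has at least three rows;
\item $\Gamma'=\Gamma$ and $\lambda\ne[1,1]$.
\end{enumerate}
\end{prp}
\begin{proof}
In case (1) the functor $S_\lambda$ vanishes on planes. By Lemma~\ref{lem-local}(2), the Lie algebra generated by the logarithms of all meridians in $\langle t,t'\rangle$ maps isomorphically to a copy of $\mathfrak{sl}_2$ in $\fsp(V)$. Both conditions hold there.

In case (2) the second condition is automatic, since $e_{t^{\pm1}t't^{\mp1}}=\exp(\pm\ad e_t)e_{t'}$. By (1) we may assume that $\lambda=[k+m,k]$. Let $(t,t')$ be a braid pair with logarithms $e,e'$ and vectors $v,w$, where $\langle v,w\rangle=1$. By Lemma~\ref{lem-local}(2),
\[
[e,[e,e']]-2e=n(v,w):=f(v,w)(v\wedge w)^k
\]
for a form $f$ of degree $m$.

The element $(tt')^3$ commutes with $t$ and $t'$, and it acts by $-1$ on $\Span(v,w)$. So $f=0$ if $m$ is odd, and we assume that $m$ is even. Then $f$ does not depend on the common sign of $v$ and $w$. By Lemma~\ref{lem-pairs} it is the same for all braid pairs. In particular $[e',[e',e]]-2e'=n(w,-v)$. On $\Span(v,w)$ we have $N_v=v\del_w$ and $N_w=-w\del_v$. We derive three constraints on $f$.

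First, the Jacobi identity gives $[e',[e,[e,e']]]=-[e,[e',[e',e]]]$. This means
\begin{equation}\label{eq-jacobi}
w\del_v\big(f(v,w)\big)=v\del_w\big(f(w,-v)\big).
\end{equation}

Second, the braid relation $tt't^{-1}=t'^{-1}tt'$ gives $\exp(\ad e)e'=\exp(-\ad e')e$. Cancel $e+e'+[e,e']$ on both sides, and put $\varphi(z)=\sum_{j\ge0}z^j/(j+2)!$. What remains is
\begin{equation}\label{eq-braid}
\varphi(v\del_w)\big(f(v,w)\big)=\varphi(w\del_v)\big(f(w,-v)\big).
\end{equation}

Third, $e_1$ and $e_2$ commute. Computing $\ad_1^2\ad_2^2(e_0)$ in two ways gives
\[
(a_2\del_b)^2n(a_1,b)=(a_1\del_b)^2n(a_2,b).
\]
The right side is homogeneous of degree $2$ in $a_1$. So every monomial of $n(v,w)$ has degree at most $1$ in $w$, or degree exactly $2$ in $v$. Here $v\wedge w$ has degree $1$ in each variable. If $k\ge3$, this forces $f=0$. Five cases remain.

\emph{Case $k=0$, $m=2$.} Here $f=\beta v^2+\gamma vw$. Equation \eqref{eq-jacobi} gives $\gamma=0$. Then \eqref{eq-braid} reads $\beta v^2=\beta w^2$, so $\beta=0$.

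\emph{Case $k=0$, $m\ge4$.} Here $f=\alpha v^2w^{m-2}+\gamma v^{m-1}w+\beta v^m$. The terms of \eqref{eq-jacobi} with even exponents give $\gamma=0$, and the others give $2\alpha=m\beta$. In \eqref{eq-braid}, the coefficient of $vw^{m-1}$ is $0$ on the left and $\alpha/(m-1)$ on the right. So $f=0$.

\emph{Case $k=1$, $m\ge2$.} Here $f=\alpha vw^{m-1}+\beta v^m$. The coefficient of $w^m$ in \eqref{eq-jacobi} gives $\alpha=0$. Then \eqref{eq-braid} reads $\beta v^m=\beta w^m$, so $\beta=0$.

\emph{Case $k=2$, $m\ge2$.} Here $f=\alpha w^m$. The coefficient of $w^m$ in \eqref{eq-braid} gives $\alpha/2=\alpha\, m!/(m+2)!$, so $\alpha=0$.

\emph{Case $k=2$, $m=0$.} Here $n=\alpha(v\wedge w)^2$, and we use $\tau=\tau(c)$. Since $e_1,e_2,e_3$ commute,
\[
(a_1\del_b)\tau=\ad_2\ad_3\big(2e_1+n(a_1,b)\big)=2\alpha\,(a_1\wedge a_2)(a_1\wedge a_3).
\]
The same holds after a cyclic permutation of the indices. By Lemma~\ref{lem-local}(1), $\tau\in S_{[2,2]}W_0$. Write its multilinear component as
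\[
\mu_1(a_1\wedge b)(a_2\wedge a_3)+\mu_2(a_2\wedge b)(a_3\wedge a_1)+\mu_3(a_3\wedge b)(a_1\wedge a_2).
\]
The three equations become $\mu_2-\mu_3=\mu_3-\mu_1=\mu_1-\mu_2=2\alpha$. Their sum gives $\alpha=0$.
\end{proof}

\subsection{Adding one generator}

We say that a subalgebra of $\fsp(V)\ltimes M$ \emph{lifts} $\fs(W)$ if it projects isomorphically onto $\fs(W)$. For chains, the next lemma amounts to the dimension bound for the electrical Lie algebras of type $A$ in \cite{LP15}.

\begin{lem}\label{lem-step}
Let $\fk$ lift $\fs(W)$. Let $v\in V$ and $w\in W$ satisfy $\langle v,w\rangle=\pm1$, and put $K=W\cap v^\perp$. Assume that $K=0$ or $\langle w,K\rangle\ne0$. Let $\fk_0\subseteq\fk$ be the lift of $\fs(K)$, and let $f\in\fk$ be the lift of $N_w$. Suppose that $e\in N_v+M$ satisfies
\[
[e,\fk_0]=0,\qquad [e,[e,f]]=2e,\qquad [f,[f,e]]=2f .
\]
\begin{enumerate}
\item If $v\notin W$, then $\fk$ and $e$ generate a lift of $\fs(W+\QQ v)$.
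\item If $W=V$ and $r\ge2$, then $e\in\fk$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The vectors $u\in K$ with $\langle u,w\rangle\ne0$ span $K$. Hence $\fk=\fk_0+[\fk_0,f]+\QQ f$. Put $\fm=[e,\fk]$. Its dimension is at most $\dim\fk/\fk_0=\dim W$. We show that $\fk+\fm+\QQ e$ is stable under brackets with $\fk_0$, with $e$ and with $f$. Only the brackets with $\fm$ need to be checked.

The algebra $\fk_0$ preserves $\fm$, because it commutes with $e$. The space $\fm$ is spanned by $h=[e,f]$ and the elements $[e,y]$, where $y=[x,f]$ and $x\in\fk_0$. We have
\[
[e,h]=2e,\qquad [f,h]=-2f,\qquad [e,[e,y]]=[x,2e]=0.
\]
The Jacobi identity gives $[f,[e,y]]=[e,[f,y]]-[h,y]$. Applying $\ad x$ to $[f,h]=-2f$ gives $[f,[e,y]]=[h,y]-2y$. Adding the two,
\[
2[f,[e,y]]=[e,[f,y]]-2y\in\fm+\fk .
\]
So the generated algebra has dimension at most $\dim\fs(W)+\dim W+1$, which equals $\dim\fs(W+\QQ v)$. By \eqref{eq-brackets} it maps onto $\fs(W+\QQ v)$.

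(2) Let $\tilde e\in\fk$ be the lift of $N_v$. It satisfies the same three conditions as $e$. So $x=e-\tilde e\in M$ is killed by $\fs(v^\perp)$ and by $N_w^2$. By Lemma~\ref{lem-tensor}(2), $x$ is a multiple of $v^{\otimes r}$. By Lemma~\ref{lem-tensor}(1), $N_w^2v^{\otimes r}\neq0$ for $r\ge2$. Hence $x=0$.
\end{proof}

Suppose that $c$ is split on braid pairs. Let $t,t',t''$ be meridians with independent vectors, such that $(t,t')$ and $(t',t'')$ are braid pairs and $t$ commutes with $t''$. We call such a triple a \emph{chain}. By two applications of Lemma~\ref{lem-step}(1), the logarithms of a chain generate a lift. So identities between them can be checked in $\fsp(V)$.

\subsection{The triple bracket}

\begin{prp}\label{prp-tau}
If $c$ is split on braid pairs, then $\tau(c)=0$ unless $\lambda=[1^3]$. For $\lambda=[1^3]$, the element $\tau(c)$ is a multiple of $a_1\wedge a_2\wedge a_3$.
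\end{prp}
\begin{proof}
Write $\tau=\tau(c)$, $x_i=[e_i,e_0]$ and $x_{23}=[e_2,x_3]$. By Lemma~\ref{lem-local}(1), $\tau\in W_0^{\otimes r}$. By \eqref{eq-electric}, $N_{a_1}\tau=\ad_2\ad_3(2e_1)=0$.

Let $e'$ be the logarithm of $s_1'$. In the chain $s_1',s_1,s_0$, the formulas \eqref{eq-brackets} give
\[
[e_1,[e',x_1]]=-x_1+[e',e_1].
\]
Both $e_1$ and $e'$ commute with $e_2$ and $e_3$. So applying $\ad_2\ad_3$ gives $N_{a_1}N_{k_1}\tau=-\tau$. Therefore
\[
\tau=[N_{k_1},N_{a_1}]\tau=N_{k_1,a_1}\tau=(a_1\del_{a_1}+k_1\del_b)\tau .
\]
This equation holds in $(W_0+\QQ k_1)^{\otimes r}$. Its component of degree $1$ in $k_1$ shows that $b$ does not occur in $\tau$. Its component of degree $0$ shows that $\tau$ has degree $1$ in $a_1$. The same argument applies to $a_2$ and $a_3$. So $\tau$ is multilinear in $a_1,a_2,a_3$. In particular $\tau=0$ unless $r=3$.

In the chain $s_2,s_0,s_3$ we have $[e_0,x_{23}]=-x_2-x_3$. By \eqref{eq-electric}, the operator $\ad_1^2$ kills $x_2$, $x_3$ and $x_{23}$. Applying it to this identity gives
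\[
[2e_1,x_{23}]+2[x_1,\tau]=0,
\]
that is, $N_{a_1,b}\tau=-\tau$. On tensors in $a_1,a_2,a_3$, the operator $N_{a_1,b}$ acts as $-a_1\del_{a_1}-a_1\del_{a_2}-a_1\del_{a_3}$. Comparing multidegrees, we get $(a_1\del_{a_2})\tau=(a_1\del_{a_3})\tau=0$. So $\tau$ is alternating.
\end{proof}

\begin{prp}\label{prp-detect}
Suppose that $r\ge2$, that $c$ is split on braid pairs, and that $\tau(c)=0$. Then $c$ is a coboundary.
\end{prp}
\begin{proof}
For a set $Y$ of vertices, let $\fk_Y$ be the Lie algebra generated by the $e_{t_p}$ with $p\in Y$. Let $W_Y$ be the span of the corresponding $\delta_p$. The algebra $\fk_Y$ contains the logarithm of $t_{pq}$ whenever $p,q\in Y$ are adjacent. We show that $\fk_Y$ lifts $\fs(W_Y)$ for an increasing sequence of sets $Y$.

We start with the corner square. The chain $s_1,s_0,s_2$ generates a lift of $\fs(\Span(a_1,a_2,b))$. In it, the lift of $\fs(\Span(a_1,a_2))$ is spanned by $e_1$, $e_2$ and $\ad_1\ad_2(e_0)$. These commute with $e_3$, the last one because $\tau(c)=0$. By Lemma~\ref{lem-step}(1), $e_0,\dots,e_3$ generate a lift of $\fs(W_0)$. This lift contains the logarithm of $t_{2,2}=s_0s_3s_0^{-1}$, so it is the algebra $\fk_Y$ of the corner square.

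Next we add the vertices
\[
(3,1),\ (3,2),\ (4,1),\ (4,2),\ \dots,\ (d-1,1),\ (d-1,2)
\]
in this order. Then, for $j=3,\dots,d-1$, we add $(1,j),\dots,(d-1,j)$.

Let $v=(i,j)$ be the next vertex and $Y$ the set of earlier ones. We exhibit a neighbor $w\in Y$ of $v$ and a set $\Sigma$ of meridians with these properties:
\begin{itemize}
\item the members of $\Sigma$ commute with $t_v$, and their logarithms lie in $\fk_Y$;
\item their vectors are connected, and they span $W_Y$ together with $\delta_w$;
\item their vectors are not all orthogonal to $\delta_w$.
\end{itemize}

If $i=1$ or $j=1$, then $Y$ is a rectangle with at least two vertices on each side. The vertex $v$ has a single neighbor $w$ in $Y$, and $w$ is a corner of $Y$. Take $\Sigma=\{t_p: p\in Y\smallsetminus\{w\}\}$.

Otherwise the neighbors of $v$ in $Y$ are $w=(i-1,j-1)$, $q=(i,j-1)$ and $q'=(i-1,j)$. Put $Y'=Y\smallsetminus\{w,q,q'\}$ and
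\[
\Sigma=\{t_p:p\in Y'\}\cup\{t_{wq},t_{wq'}\}.
\]
These meridians commute with $t_v$ by Theorem~\ref{thm-lonne} and \eqref{eq-triangle}, and $\langle\delta_w,\delta_w+\delta_q\rangle=1$. It remains to check connectedness.
\begin{itemize}
\item If $j=2$, then $i\ge3$ and $Y'=\{1,\dots,i-2\}\times\{1,2\}$. The vector $\delta_w+\delta_q$ pairs nontrivially with $\delta_{i-2,1}$, and $\delta_w+\delta_{q'}$ pairs nontrivially with $\delta_{i-2,2}$.
\item If $j\ge3$, then $Y'$ contains all vertices with second coordinate at most $j-2$. Every other vertex of $Y'$ is joined to these within $Y'$ by lowering its second coordinate. The vector $\delta_w+\delta_q$ pairs nontrivially with $\delta_{i,j-2}$, and $\delta_w+\delta_{q'}$ pairs nontrivially with $\delta_{i-1,j-2}$.
\end{itemize}

In every case the vectors of $\Sigma$ span $K=W_Y\cap\delta_v^\perp$. By Lemma~\ref{lem-generate}, $e_{t_v}$ commutes with the lift of $\fs(K)$ in $\fk_Y$. So Lemma~\ref{lem-step} applies with $f=e_{t_w}$. By Lemma~\ref{lem-basis} we are in its case (1) while $j\le d-2$, and in its case (2) when $j=d-1$. We conclude that the logarithms of all the $t_p$ generate a lift $\fk$ of $\fsp(V)$.

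For $\gamma\in\Gamma$, let $\fk^\gamma$ be generated by the logarithms of the $\gamma t_p\gamma^{-1}$. Since $c$ is split on braid pairs, $\fk^{\gamma t_q^{\pm1}}\subseteq\fk^\gamma$ for all $\gamma$ and $q$. Hence $\fk^\gamma=\fk$ for all $\gamma$, and so $\hat\rho(\Gamma')$ normalizes $\fk$.

By Whitehead's lemma we can change $c$ by a coboundary so that $\fk=\fsp(V)$. Since $M$ has no invariants, the normalizer of $\fsp(V)$ in $M\rtimes\Sp(V)$ is $\Sp(V)$. So now $c=0$.
\end{proof}

\begin{cor}\label{cor-bound}
Suppose that $\lambda$ has at least three rows, or that $\Gamma'=\Gamma$ and $\lambda\notin\{\emptyset,[1],[1,1]\}$. Then $H^1(\Gamma',V_\lambda)=0$ if $\lambda\ne[1^3]$, and $\dim H^1(\Gamma',V_{[1^3]})\le1$.
\end{cor}
\begin{proof}
By Proposition~\ref{prp-split}, all cocycles are split on braid pairs. By Proposition~\ref{prp-detect}, the kernel of the linear map $c\mapsto\tau(c)$ consists of coboundaries. Proposition~\ref{prp-tau} bounds its image.
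\end{proof}

\section{The extension groups}\label{sec-final}

\subsection{The Radon transform and the partitions $[1]$ and $[1,1]$}

For these two partitions we first show that cocycles have no residue along the discriminant. We then compute with an incidence variety, which is a Radon transform in the sense of \cite{Br86}.

\begin{lem}\label{lem-residue}
Let $M$ be $V$ or $V_{[1,1]}=\bigwedge^2V/\QQ\omega$. Every cocycle $c\colon\Gamma\to M$ restricts to a coboundary on the group generated by a meridian.
\end{lem}
\begin{proof}
We must show that $m_t\in N_\delta M$ for a meridian $t$ with vector $\delta$. If a meridian $t'$ with vector $u$ commutes with $t$, then $[e_t,e_{t'}]=0$ reads
\begin{equation}\label{eq-commute}
N_um_t=N_\delta m_{t'} .
\end{equation}
By Proposition~\ref{prp-centralizer} and Lemma~\ref{lem-generate}, the class of $m_t$ in $M/N_\delta M$ is therefore killed by $\fs(\delta^\perp)$. Choose $\epsilon$ with $\langle\delta,\epsilon\rangle=1$, and put $V'=\Span(\delta,\epsilon)^\perp$.

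Let $M=V$. The invariants of $\fsp(V')$ in $V/\QQ\delta$ are spanned by $\epsilon$. But $N_{\delta,u}\epsilon=u$ for $u\in V'$. So the class of $m_t$ is zero.

Let $M=V_{[1,1]}$. Then $N_\delta M=\delta\wedge V'$, and the invariants of $\fsp(V')$ in $M$ are spanned by $\delta\wedge\epsilon$. So $m_t=\delta\wedge w$ for some $w\in V$, and we must show that $\kappa=\langle\delta,w\rangle$ is zero. By conjugacy, $\kappa$ is the same for all meridians.

Consider a smooth curve of degree $d-1$ together with a transversal line. Its $d-1$ nodes impose independent conditions on forms of degree $d$. So the discriminant has normal crossings at this curve, and we get commuting meridians $t_1,\dots,t_{d-1}$. Their vanishing cycles cut the nearby smooth curve into two connected pieces. With suitable signs, the only relation among their vectors is thus $\delta_1+\dots+\delta_{d-1}=0$.

Write $m_{t_i}=\delta_i\wedge w_i$. For $i\ne j$ the element $\delta_i\wedge\delta_j$ is nonzero in $M$, so \eqref{eq-commute} gives $\langle\delta_i,w_j\rangle+\langle\delta_j,w_i\rangle=0$. Hence
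\[
0=\sum_{i,j}\langle\delta_i,w_j\rangle=(d-1)\kappa . \qedhere
\]
\end{proof}

\begin{prp}\label{prp-small}
We have $H^1(U,\VV_\lambda)=0$ for $\lambda=\emptyset$, $[1]$ and $[1,1]$.
\end{prp}
\begin{proof}
Let $P$ be the projective space of curves of degree $d$. Since $U$ is the complement of an irreducible hypersurface in $P$, we have $H^1(U,\QQ)=0$.

The intersection cohomology $IH^1(P,\VV_\lambda)$ does not change if we remove the singular locus of the discriminant, which has codimension at least two in $P$. So it consists of the classes in $H^1(U,\VV_\lambda)$ that restrict to zero on a meridian. By Lemma~\ref{lem-residue}, it is all of $H^1(U,\VV_\lambda)$ for $\lambda=[1]$ and $[1,1]$.

For $k=1,2$, let $X_k$ be the variety of pairs $(Z,C)$, where $C\in P$ and $Z\subset C$ is a subscheme of length $k$. It is a projective bundle over the Hilbert scheme of $k$ points in $\PP^2$. So it is smooth and projective, and it has no odd cohomology. The map $\pi\colon X_k\to P$ is smooth over $U$, and its fibers there are the symmetric powers $C^{(k)}$. By the decomposition theorem \cite{BBD82}, there is an embedding
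\[
\bigoplus_{i+j=l}IH^i\big(P,(R^j\pi_*\QQ)|_U\big)\hookrightarrow H^l(X_k,\QQ).
\]

For $k=1$ and $l=2$, the right side has dimension two. The terms with $j=0$ and $j=2$ already account for this, so $IH^1(P,\VV_{[1]})=0$. For $k=2$, the local system $\VV_{[1,1]}$ is a summand of $(R^2\pi_*\QQ)|_U$. So $IH^1(P,\VV_{[1,1]})$ embeds in $H^3(X_2,\QQ)=0$.
\end{proof}

\subsection{The Johnson class}

The Johnson homomorphism $J$ maps the Torelli group equivariantly to $V_{[1^3]}=\bigwedge^3V/V$. Suppose that disjoint nonseparating curves $z,z'$ bound a subsurface of genus one, and that $\alpha,\beta$ are curves in this subsurface that meet once. Writing $T$ for Dehn twists, we have $J(T_{z'}T_z^{-1})=\pm z\wedge\alpha\wedge\beta$; see \cite{J80} or \cite[\S6.6]{FM12}. By \cite{M93}, $J$ is the restriction of a class in $H^1(\Mod_g,V_{[1^3]})$. This is the \emph{Johnson class}.

\begin{lem}\label{lem-johnson}
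The Johnson class is nonzero on every subgroup of finite index in $\Gamma$.
\end{lem}
\begin{proof}
Take an irreducible curve of degree $d$ whose only singularity is an ordinary triple point. The Milnor fiber $F$ is a torus with three holes, and its complement in the nearby smooth curve is connected. Forms of degree $d$ give a versal deformation of this $D_4$ singularity. So the image of $\Gamma$ in $\Mod_g$ contains the Dehn twists along three disjoint curves $\alpha_1,\alpha_2,\alpha_3$ in $F$, and along a curve $\beta$ that meets each of them once. The $\alpha_i$ cut $F$ into three pairs of pants, each containing a boundary circle of $F$. Hence their union does not separate the closed surface, and their classes in $V$ are independent.

By the chain relation, $(T_{\alpha_1}T_\beta T_{\alpha_2})^4=T_zT_{z'}$, where $z$ and $z'$ bound a neighborhood of $\alpha_1\cup\beta\cup\alpha_2$. Their classes are $\pm\alpha_1\pm\alpha_2$. One of them, say $z$, is disjoint from $\alpha_3$. So the image of $\Gamma$ contains
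\[
\psi=[T_{\alpha_3},T_zT_{z'}]=[T_{\alpha_3},T_{z'}T_z^{-1}].
\]
This element lies in the Torelli group, and
\[
J(\psi)=\pm(T_{\alpha_3}-1)(\alpha_1\wedge\alpha_2\wedge\beta)=\pm\alpha_1\wedge\alpha_2\wedge\alpha_3\ne0 .
\]
Hence $J$ is nonzero on every positive power of $\psi$. A coboundary vanishes on all elements that act trivially on $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The first cohomology of a connected space with coefficients in a local system is that of its fundamental group. Corollary~\ref{cor-bound} and Proposition~\ref{prp-small} give the upper bounds. Lemma~\ref{lem-johnson} provides the nonzero class.
\end{proof}

\subsection{Normal functions and relative completion}

Each $\VV_\lambda$ underlies a polarizable variation of Hodge structure, which we may twist by $\QQ(k)$. The extensions of $\QQ$ by such a variation, in the category of admissible variations of mixed Hodge structure, are its (higher) normal functions with rational coefficients. The Ceresa cycle gives one for $\VV_{[1^3]}$ in weight $-1$. By \cite{H95}, its cohomology class is a nonzero multiple of the Johnson class.

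\begin{cor}
Let $\lambda\ne\emptyset$, and let $\VV$ be a Tate twist of $\VV_\lambda$. If $\lambda=[1^3]$ and $\VV$ has weight $-1$, then the group $\Ext^1(\QQ,\VV)$ of admissible extensions on $U$ is one-dimensional and spanned by the Ceresa normal function. In all other cases it is zero.
\end{cor}
\begin{proof}
Let $\mathbb E$ be an extension that splits as a local system. By the theorem of the fixed part \cite{SZ85}, $H^0(U,\mathbb E)$ is a constant subvariation. It maps isomorphically to $\QQ$, so $\mathbb E$ splits. Thus $\Ext^1(\QQ,\VV)$ embeds in the space of Hodge classes of type $(0,0)$ in $H^1(U,\VV)$.

By Theorem~\ref{thm-main}, this cohomology group is zero unless $\lambda=[1^3]$. In that case it is spanned by the class of the Ceresa cycle. This class has type $(0,0)$ in weight $-1$, and hence in no other weight.
\end{proof}

\begin{cor}
Let $\mathcal T$ be the kernel of $\rho\colon\Gamma\to\Sp(V)$, and let $\lambda\ne\emptyset$. Then $\Hom_\Gamma(\mathcal T,V_\lambda)$ is spanned by the Johnson homomorphism if $\lambda=[1^3]$, and it is zero otherwise.
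\end{cor}
\begin{proof}
By \cite{B86}, $\rho(\Gamma)$ has finite index in $\Sp_{2g}(\ZZ)$. Hence $H^k(\rho(\Gamma),V_\lambda)=0$ for $k<g$, by Borel's vanishing theorem in the range given in \cite{T19}. The five-term exact sequence then identifies $\Hom_\Gamma(\mathcal T,V_\lambda)$ with $H^1(\Gamma,V_\lambda)$.
\end{proof}

\begin{cor}
Let $\fu$ and $\fu_g$ be the Lie algebras of the prounipotent radicals of the completions of $\Gamma$ and of $\Mod_g$ relative to $\Sp(V)$. Then $H_1(\fu)\simeq V_{[1^3]}$. In particular $\fu$ is topologically finitely generated, and the natural map $\fu\to\fu_g$ induces an isomorphism on abelianizations.
\end{cor}
\begin{proof}
The abelianization of $\fu$ is $\prod_\lambda H^1(\Gamma,V_\lambda)^*\otimes V_\lambda$, and likewise for $\Mod_g$ \cite{H97}. Now apply Theorem~\ref{thm-main}, together with Hain's computation of $H^1(\Mod_g,V_\lambda)$ in \cite{H95}.
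\end{proof}

\end{document}
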